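# How many derivatives does a volume-preserving integrator need?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when all divergence-free differential equations on $\mathbb R^d$ can be integrated with exact volume preservation from finitely many point evaluations of the vector field and its derivatives up to order $k$. This is possible if and only if $d\le N_k$, where $N_k=2,3,5,11,47,923,\dots$ are the Hamilton numbers. Hence no scheme with bounded derivative order preserves volume in all dimensions. This answers negatively, for all such schemes, the question of whether a volume-preserving aromatic B-series integrator exists. In each fixed dimension, however, there are volume-preserving integrators of every order that use no integral or potential of the vector field.

## 1. The problem and the result

Let $E_k$ be the space of divergence-free polynomial vector fields of degree at most $k$ on $\mathbb R^d$, and put $J^k=\mathbb R^d\times E_k$. The jet $j^kf(z)\in J^k$ of a divergence-free field $f$ consists of the base point $z$ and the degree-$k$ Taylor polynomial of $y\mapsto f(z+y)$.

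**Definition.** A *$k$-jet method* for $\dot x=f(x)$ is a scheme with finitely many stages,

$$
\begin{aligned}
Z_i&=x+h\,G_i\big(h,x,j^kf(Z_1),\dots,j^kf(Z_s)\big),\qquad 1\le i\le s,\\
\Phi_h^f(x)&=x+h\,G_0\big(h,x,j^kf(Z_1),\dots,j^kf(Z_s)\big).
\end{aligned}\tag{1}
$$

The $G_i$ are arbitrary maps that are smooth near all points $(0,x,w,\dots,w)$ with $w\in J^k$ based at $x$. We require consistency:
$$G_0(0,x,j^kf(x),\dots,j^kf(x))=f(x).$$
For small $h$ the stages are defined by the implicit function theorem. The method *preserves volume* if, for every smooth divergence-free $f$, we have $\det D\Phi_h^f(x)=1$ for $(h,x)$ in a neighbourhood of $\{0\}\times\mathbb R^d$.

The class contains explicit, implicit and partitioned Runge–Kutta methods, and Taylor, multiderivative, Rosenbrock and exponential methods. Their coefficients may depend smoothly on finitely many *aromas*, that is, scalar contractions such as $\operatorname{tr}(f'^2)$. No equivariance is assumed.

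### Previous results

*Constructions.* The known volume-preserving methods for general $f$ in dimension $d\ge3$ are the splitting of Feng and Shang [FS] and the generating-function methods of Shang [Sh] and Quispel [Q]; see the survey [IQ]. They require integrals of $f$ or its derivatives, or potentials for $f$. Integrals can be avoided for special fields, such as polynomial ones [XZ].

*Obstructions.* Runge–Kutta methods do not preserve volume when $d\ge3$ [FS]. Chartier and Murua [CM] and Iserles, Quispel and Tse [IQT] proved that the exact flow is the only volume-preserving B-series; see also [DL].

Munthe-Kaas and Verdier [MV] then asked for a volume-preserving integrator with an *aromatic* B-series. Formal series with this property exist, but no defining equations for such a method were found [Bo]. Laurent, McLachlan, Munthe-Kaas and Verdier [LMMV] classified the formal series and excluded aromatic Runge–Kutta methods. They also highlighted the open problem of finding a volume-preserving method whose complexity is independent of the dimension. Aromatic exponential methods remained candidates [La], and the search continues in [ZB, BMV].

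### What is new

Define
$$
N_0=2,\qquad N_k=2+\sum_{j=1}^k(-1)^{j+1}\binom{N_{k-j}}{j+1}.\tag{2}
$$
These are the Hamilton numbers from the theory of equations [SH].

| $k$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|
| $N_k$ | 2 | 3 | 5 | 11 | 47 | 923 | 409619 |

**Theorem 1.** *For $d\ge2$ and $k\ge0$ the following are equivalent.*

- *(a) There is a volume-preserving $k$-jet method on $\mathbb R^d$.*
- *(b) There are such methods of arbitrarily high order, with polynomial maps $G_i$.*
- *(c) $d\le N_k$.*

**Corollary 2.**

1. *No family of $k$-jet methods with fixed $k$ preserves volume in all dimensions, even if the number of stages grows with $d$. In particular, no aromatic B-series method given by a scheme (1) with $k$ independent of $d$ preserves volume in all dimensions.*
2. *Methods (1) using only $f$ fail for $d\ge3$. Methods using only $f$ and $f'$, with arbitrary smooth matrix functions, traces and determinants, fail for $d\ge4$.*
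3. *Every dimension admits volume-preserving methods without integrals or potentials. The least possible derivative order is $\log_2\log_2d+O(1)$.*

The corollary follows from Theorem 1 and Lemma 3 below.

The theorem does not cover schemes containing integrals of $f$, or maps $G_i$ that are singular when stages coincide. Our methods are not affine equivariant, and we do not decide whether an equivariant one exists in a single fixed dimension $d\ge3$ when $k$ is large.

### Approach

Our approach has a parallel in the work of Bronasco and Laurent [BL] on ergodic stochastic equations. To control an invariant measure, they work modulo integration by parts, reduce to a normal form, and substitute the resulting modified field into the integrator.

We use integration by parts in both directions. For the construction, it reduces $f$ to a field in the span of two fixed vector fields. For the obstruction, we give each stage its own copy of $f$, in the spirit of their decorated series. The linearised contribution of a stage, modulo integration by parts, is then a single number. We show that this number can be nonzero only if two vector fields generate all directions in $k$ rounds of brackets.

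The implication (b)⇒(a) is trivial. We prove (c)⇒(b) in Section 3 and (a)⇒(c) in Sections 4–6. Throughout, vector fields also act as derivations.

## 2. Brackets of bounded depth

We use a Hall set ordered by depth. The arguments adapt standard Hall-set arguments [Re] and the monomial vector fields of Grayson and Grossman [GG].

Build a list of elements, each identified with its position in the list. Elements $1,2$ have depth $0$, and $r(1)=r(2)=0$. The elements of depth $k+1$ are the pairs $(a,b)$ of elements such that
$$a\text{ has depth }k,\qquad r(a)\le b<a.$$
Append them in any order, and put $r((a,b))=b$. Thus $3=(2,1)$, and we may take $4=(3,1)$, $5=(3,2)$.

**Lemma 3.** *There are $N_k$ elements of depth at most $k$. For $k\ge3$, we have $2^{2^{k-3}}\le N_k\le2^{2^k}$.*

*Proof.* In this proof let $N_k$ denote the number of such elements. Let $S_m(k)$ count the tuples $(c,b_1,\dots,b_m)$ with $3\le c\le N_k$ and $r(c)>b_1>\dots>b_m\ge1$. Then $S_0(k)=N_k-2$ and $S_m(0)=0$.

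Writing $c=(a,b)$, we see that $S_m(k+1)$ counts the chains $N_k\ge a>b>b_1>\dots>b_m\ge1$ with $b\ge r(a)$. Therefore
$$S_m(k+1)=\binom{N_k}{m+2}-S_{m+1}(k),$$
and iteration gives (2).

The upper bound follows from $N_{k+1}\le2+\binom{N_k}2\le N_k^2$. For the lower bound put $n_k=N_k-N_{k-1}$. Any two distinct elements of depth $k$ form an admissible pair, so $n_{k+1}\ge\binom{n_k}2\ge n_k^2/3$ when $n_k\ge3$. Since $n_3=6$, we get $n_k\ge3\cdot2^{2^{k-3}}$. ∎

Given two vector fields $W_1,W_2$, define $W_{(a,b)}=[W_b,W_a]$.

**Lemma 4.** *If $j<i\le N_k$, then $[W_j,W_i]$ is an integer combination of the $W_c$ with $j<c\le N_{k+1}$.*

*Proof.* Use induction on $k$ and, for fixed $k$, descending induction on $j$. If $r(i)\le j$, the bracket is $W_{(i,j)}$. This covers $k=0$.

Otherwise $i=(a,b)$ with $j<b<a\le N_{k-1}$, and
$$[W_j,W_i]=[[W_j,W_b],W_a]+[W_b,[W_j,W_a]].$$
By the case $k-1$, the inner brackets are combinations of $W_c$ with $j<c\le N_k$. Each remaining bracket then has both indices in $(j,N_k]$, and the descending induction applies. ∎

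**Lemma 5.** *On $\mathbb R^d$ there are divergence-free polynomial fields $W_1,W_2$, with flows polynomial in time and space, such that $\det(W_1,\dots,W_d)\equiv1$.*

*Proof.* Call $c$ an *$n$-descendant* of $i$ if
$$c=(\cdots((i,b_1),b_2)\cdots,b_m),\qquad m\ge0,\quad\text{all }b_t>n.$$
Necessarily $b_1\le\dots\le b_m$. Put $z^{c/i}=z^\gamma/\gamma!$, where $\gamma_b$ is the number of $b_t$ equal to $b$. Every $c\ge2$ is a $0$-descendant of $2$. Set
$$W_1=\partial_1,\qquad W_2=\sum_{c=2}^dz^{c/2}\,\partial_c.$$
The coefficient of $\partial_c$ involves only $z_1,\dots,z_{c-1}$. Hence both fields are divergence-free and have polynomial flows.

Let $H_n=\{z_1=\dots=z_n=0\}$. We claim that if $r(i)\le n<i\le d$, then
$$W_i=\sum_cz^{c/i}\,\partial_c\quad\text{on }H_n,\tag{3}$$
where $c\le d$ runs over the $n$-descendants of $i$. For $n=0$ this is the definition.

Assume (3) for some $n<d$. The element $n+1$ is its own only $n$-descendant, so $W_{n+1}=\partial_{n+1}$ on $H_n$. Suppose $r(i')\le n+1<i'\le d$. Then $i'$ arises from some $i>n+1$ with $r(i)\le n$ by appending $n+1$ exactly $m\ge0$ times. The fields in (3) are tangent to $H_n$, so their brackets can be computed on $H_n$. This gives
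$$W_{i'}=\sum_c(\partial_{n+1}^mz^{c/i})\,\partial_c\quad\text{on }H_n.$$
On $H_{n+1}$ only the terms with $\gamma_{n+1}=m$ survive. These are the $(n+1)$-descendants of $i'$, with coefficients $z^{c/i'}$. This proves (3). In particular, $W_i(0)=\partial_i$ for all $i\le d$.

Give $z_c$ the weight $\omega_c$, where $\omega_1=\omega_2=1$ and $\omega_{(a,b)}=\omega_a+\omega_b$. Then $W_i$ lowers weights by $\omega_i$, so its $c$-th component is homogeneous of weight $\omega_c-\omega_i$. The determinant is thus a polynomial of weight $0$, and equals its value $1$ at the origin. ∎

## 3. The construction

The basic step is a symplectic Euler step along two flows that need not commute.

**Lemma 6.** *Let $A,B$ be divergence-free fields with flows $e^{tA},e^{tB}$. Let $u,v$ be functions with $\operatorname{div}(uA+vB)=0$. For small $h$, the map $x\mapsto x'$ defined by*
$$x=e^{-hu(z)A}(z),\qquad x'=e^{hv(z)B}(z)\tag{4}$$
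*preserves volume, and $x'=x+h(uA+vB)(x)+O(h^2)$.*

*Proof.* For a function $\tau$, the Jacobian matrix of $z\mapsto e^{\tau(z)A}(z)$ is
$$De^{tA}(z)\big|_{t=\tau(z)}\,\big(I+A(z)\nabla\tau(z)^T\big).$$
Its determinant is $1+A\tau$. The two maps in (4) therefore have determinants $1-hAu$ and $1+hBv$. These agree because $Au+Bv=\operatorname{div}(uA+vB)=0$. The expansion in $h$ is immediate. ∎

For an antisymmetric matrix field $\Theta$, write $(\operatorname{Div}\Theta)^l=\sum_m\partial_m\Theta^{ml}$. This field is always divergence-free.

**Lemma 7 (normal form).** *Let $d\le N_k$, and take $W_1,W_2$ from Lemma 5. Every vector field $f$ can be written as*
$$f=uW_1+vW_2+\operatorname{Div}\Theta.$$
*Here $u,v,\Theta$ are linear differential expressions in $f$ with polynomial coefficients. The orders of $u,v$ are at most $k$, and the order of $\Theta$ is at most $k-1$.*

*Proof.* By Lemma 5, $f=\sum_{c\le d}\varphi_cW_c$, where each $\varphi_c$ is linear in $f$ with polynomial coefficients. All $W_c$ are divergence-free, so for $c=(a,b)$ we have the integration-by-parts identity
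$$\varphi W_c=(W_a\varphi)W_b-(W_b\varphi)W_a+\operatorname{Div}\big(\varphi\,(W_bW_a^T-W_aW_b^T)\big).$$
Apply it to all terms of depth $k$, then to those of depth $k-1$, and so on down to depth $1$. Each application lowers the depth and costs one derivative. When depth $j$ is reached, its coefficients therefore have order at most $k-j$. ∎

For $d=3$ this is the reduction underlying Rumin's complex [Ru].

**Proof of (c)⇒(b).** Let $\operatorname{div}f=0$. Lemma 7 gives
$$f=(uW_1+vW_2)+\sum_{m<l}\big(-(\partial_l\Theta^{ml})\,\partial_m+(\partial_m\Theta^{ml})\,\partial_l\big).$$
Each summand is divergence-free and has the form required in Lemma 6. Its two coefficients are polynomials in $j^kf(z)$, and its two flows are polynomial.

The first equation in (4) can be written as $z=e^{hu(z)A}(x)$. The composition $\Phi_h$ of the steps for all summands is therefore a consistent scheme (1) with polynomial $G_i$. It preserves volume and has at most $1+\binom d2$ stages.

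We raise the order by two standard facts [HLW, §§II.3–II.4]. First, $\Phi_{h/2}\circ\Phi_{-h/2}^{-1}$ is symmetric of order $2$. Second, if $\Psi_h$ is symmetric of order $2q$, then
$$\Psi_{\gamma h}\circ\Psi_{(1-2\gamma)h}\circ\Psi_{\gamma h},\qquad\gamma=\big(2-2^{1/(2q+1)}\big)^{-1},$$
is symmetric of order $2q+2$. The inverse of a step (4) is again such a step, with $(A,u)$ and $(B,v)$ exchanged and $h$ replaced by $-h$. All these compositions are thus volume-preserving $k$-jet methods with polynomial $G_i$. ∎

**Example ($d=3$, $k=1$).** Write $f=(f^1,f^2,f^3)$, and put $V=\partial_2+z_1\partial_3$ and $\varphi=f^3-z_1f^2$. For each row below in turn, solve the scalar equation $z=x+hu(z)(1,0,0)^T$ and replace $x$ by $z+hv(z)B(z)$.

| $B$ | $u$ | $v$ |
|---|---|---|
| $V$ | $f^1+V\varphi$ | $f^2-\partial_1\varphi$ |
| $\partial_2$ | $-\partial_2\varphi$ | $\partial_1\varphi$ |
| $\partial_3$ | $-z_1\partial_3\varphi$ | $\varphi+z_1\partial_1\varphi$ |

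This method is consistent, uses only $f$ and $f'$, and preserves volume for every divergence-free $f$ on $\mathbb R^3$.

## 4. An index defined by integration by parts

A *plane wave* of degree $m$ is a polynomial field
$$e_m(\xi,\eta)(y)=\frac{(\xi\cdot y)^m}{m!}\,\eta,\qquad\xi\ne0,\quad\xi\cdot\eta=0.$$
It is divergence-free, and $\partial_je_{m+1}(\xi,\eta)=\xi_je_m(\xi,\eta)$.

**Lemma 8.**

- *(a) The plane waves of degree $m$ span the homogeneous divergence-free fields of degree $m$.*
- *(b) Given $s,m$, there is an $n$ such that arbitrary divergence-free $m$-jets at up to $s$ distinct points are attained by an element of $E_n$. If $f_0\in E_n$ attains given data, then nearby jets at nearby points are attained by elements near $f_0$.*

*Proof.* (a) A linear functional on homogeneous fields of degree $m$ has the form $g\mapsto\sum_iP_i(\partial)g^i$, with $P_i$ homogeneous of degree $m$. If it kills all plane waves, then $P(\xi)$ is parallel to $\xi$, so $\xi_iP_j=\xi_jP_i$. Hence $P=\tau(\xi)\xi$ for a polynomial $\tau$. The functional is then $\tau(\partial)\operatorname{div}$, which kills all divergence-free fields.

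(b) By the Poincaré lemma, each prescribed Taylor polynomial equals $\operatorname{Div}\Theta$ for an antisymmetric polynomial matrix $\Theta$. Apply Hermite interpolation to the $(m+1)$-jets of these matrices. The last assertion holds because evaluation is a surjective linear map that depends continuously on the points. ∎

Let $R$ be a linear differential operator from vector fields to vector fields, with smooth coefficients. Write $\operatorname{div}(Rg)=\sum_{j,\alpha}a_{j,\alpha}\partial^\alpha g^j$, and let $\epsilon_1=(1,0,\dots,0)$. The *index* of $R$ is the function
$$\iota(R)=\sum_\alpha(-\partial)^\alpha a_{1,\alpha+\epsilon_1}.$$
It is linear in $R$, and $\iota(\mathrm{id})=1$. A star will denote the formal adjoint.

**Lemma 9.** *Suppose $R$ has order at most $k$ and maps divergence-free fields to divergence-free fields. Then $\operatorname{div}\circ R=T\circ\operatorname{div}$ for a scalar operator $T$ of order at most $k$. Moreover $\iota(R)=T^*1$, and this function is locally constant.*

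*Proof.* At each point, $\operatorname{div}\circ R$ is a linear functional on polynomial fields of degree at most $k+1$ that vanishes on $E_{k+1}$. It therefore factors uniquely through the surjection $\operatorname{div}$ onto polynomials of degree at most $k$. This defines $T=\sum t_\alpha\partial^\alpha$. Comparing coefficients gives $t_\alpha=a_{1,\alpha+\epsilon_1}$, so $\iota(R)=T^*1$. Taking adjoints gives
$$\nabla\circ T^*=R^*\circ\nabla.\tag{5}$$
Applied to the function $1$, this shows $\nabla(T^*1)=0$. ∎

The next lemma will be applied to (5) when $R$ takes values in the span of two fields. Let $\mathbb F$ be the fraction field of $\mathbb R[[z_1,\dots,z_d]]$, and let $\mathcal X=\bigoplus_j\mathbb F\partial_j$. Let $\mathcal D_m$ be the space of scalar differential operators of order at most $m$ over $\mathbb F$, with $\mathcal D_{-1}=0$.

**Lemma 10.** *Let $W_1,W_2\in\mathcal X$ and $P\in\mathcal D_k$. Suppose that $P(1)\ne0$ and*
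$$\partial_j\circ P\in\mathcal D_kW_1+\mathcal D_kW_2\qquad(1\le j\le d).$$
*Then $d\le N_k$.*

*Proof.* Let $\Delta_j$ be the $\mathbb F$-span of the brackets $W_1,\dots,W_{N_j}$. Lemma 4 and the Leibniz rule give $[\Delta_j,\Delta_j]\subset\Delta_{j+1}$. It suffices to prove $\Delta_k=\mathcal X$.

Choose a basis $Q_1,\dots,Q_d$ of $\mathcal X$ such that each $\Delta_j$ is spanned by an initial segment. The ordered monomials $Q_{i_1}\cdots Q_{i_m}$, with $i_1\ge\dots\ge i_m$, form an $\mathbb F$-basis of the differential operators. Put
$$I_n=\sum_{m=1}^n\mathcal D_{m-1}\Delta_{n-m}.$$

*Claim: $I_n$ is spanned by the ordered monomials with $1\le m\le n$ and $Q_{i_m}\in\Delta_{n-m}$.*

These monomials lie in $I_n$. Conversely, we show by induction on $m$ that $\mathcal D_{m-1}\Delta_{n-m}$ lies in their span. We may work modulo $\mathcal D_{m-2}\Delta_{n-m+1}$. It then suffices to treat products $Q_{i_1}\cdots Q_{i_m}$ with $Q_{i_m}\in\Delta_{n-m}$, and their first $m-1$ factors may be permuted freely.

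If $i_m$ is not the smallest index, move a factor of smallest index to position $m-1$. That factor also belongs to $\Delta_{n-m}$. Exchanging the last two factors thus changes the product by an element of $\mathcal D_{m-2}\Delta_{n-m+1}$. Ordering the first $m-1$ factors now proves the claim.

Principal symbols $\sigma$ lie in the polynomial ring $\operatorname{Sym}_{\mathbb F}\mathcal X$. By the claim, for $0\le m\le n$, the symbols of the order-$m$ elements of $I_n$ are exactly the nonzero forms of degree $m$ in the ideal $(\Delta_{n-m})$. This ideal is prime, since it is generated by linear forms.

By hypothesis $\mathcal XP\subset I_{k+1}$. Also $\mathcal XI_k\subset I_{k+1}$, and every element of $I_k$ kills $1$. In particular $0\notin P+I_k$. Choose $P'\in P+I_k$ of least order $m\le k$.

Suppose there is a field $W\in\mathcal X\setminus\Delta_k$. Then $WP'\in I_{k+1}$ has order $m+1$, so
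$$\sigma(W)\sigma(P')\in(\Delta_{k-m}).$$
Since $W\notin\Delta_{k-m}$, primality gives $\sigma(P')\in(\Delta_{k-m})$. Thus $P'$ has the same principal symbol as an element of $I_k$. Subtracting that element contradicts the minimality of $m$. ∎

## 5. Maps that evaluate the field at one point

Let $U\subset J^k$ be open and convex, and let $X,Y:U\to\mathbb R^d$ be smooth. Write $X_f(z)=X(j^kf(z))$, and similarly $Y_f$. As in (4), we think of the map $X_f(z)\mapsto Y_f(z)$. The matrix $DX_f(z)$ depends only on $j^{k+1}f(z)$, and it is affine in the derivatives of order $k+1$.

Fix a degree-preserving linear projection $\pi$ from polynomial fields onto divergence-free polynomial fields. For any vector field $g$, let $g_z$ be its degree-$k$ Taylor polynomial at $z$, and put
$$\delta X_f(g)(z)=dX(j^kf(z))[\pi g_z].$$
Here the derivative is taken in the $E_k$ direction. Define the operator
$$R_f=\operatorname{adj}(DY_f)\,\delta Y_f-\operatorname{adj}(DX_f)\,\delta X_f,\tag{6}$$
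where $\operatorname{adj}$ is the adjugate matrix. It has order at most $k$.

**Proposition 11.** *Assume the following.*

- *(i) $\det DX_f=\det DY_f=:\rho$ at all $(k+1)$-jets over $U$.*
- *(ii) Over each point of $U$ there is a $(k+1)$-jet with $\rho\ne0$.*
- *(iii) $\iota(R_f)(z)\ne0$ for some $f$ and $z$.*

*Then $d\le N_k$.*

The idea is that the index does not depend on $f$. We may therefore compute it at a field for which $\rho$ vanishes to infinite order. At such a field both adjugates in (6) have, formally, rank at most one.

*Proof.* **Step 1: the index is a constant $\lambda\ne0$.** For divergence-free $g$, the Piola identity gives
$$\frac d{d\varepsilon}\Big|_{\varepsilon=0}\det DX_{f+\varepsilon g}=\operatorname{div}\big(\operatorname{adj}(DX_f)\,\delta X_f(g)\big).$$
By (i), $R_f$ therefore maps divergence-free fields to divergence-free fields. By Lemma 9, $\iota(R_f)$ is locally constant in $z$.

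By its definition, $\iota(R_f)(z)=F(j^{2k+2}f(z))$ for a smooth function $F$ on the convex set of $(2k+2)$-jets over $U$. Suppose $F$ depends only on $m$-jets. Adding to $f$ the wave $e_{m+1}(\xi,\eta)$ centred at $z$ changes $\partial_j[F(j^mf)](z)$ by $\xi_j\,dF[e_m(\xi,\eta)]$. This change must vanish. By Lemma 8(a), $F$ is independent of the derivatives of order $m$.

Descending on $m$, we find that $F$ depends only on $z$. Hence it is a constant $\lambda$, and $\lambda\ne0$ by (iii).

**Step 2: $\rho$ has a simple zero.** Since $\lambda\ne0$, the maps $X,Y$ are not both functions of $z$ alone. If neither depends on derivatives of order $k$, they descend to the projection of $U$ in $J^{k-1}$. This preserves the hypotheses and $R_f$, and $N_{k-1}\le N_k$. Exchanging $X$ and $Y$ only changes the sign of $\lambda$.

By Lemma 8(a), we may therefore assume that at some $w_0\in U$ the function
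$$p(\xi,\eta)=dX(w_0)[e_k(\xi,\eta)]$$
is not identically zero. Adding $t\,e_{k+1}(\xi,\eta)$ to a $(k+1)$-jet over $w_0$ adds $t\,p(\xi,\eta)\xi^T$ to $DX$.

We claim that the polynomial $\rho$ is not constant on the fibre over $w_0$. By (ii), $DX$ takes an invertible value $M$ on this fibre. For wave parameters $a=(\xi,\eta)$ and $a'=(\xi',\eta')$, put $K(a,a')=\xi^TM^{-1}p(a')$. Then
$$\frac{\det\big(M+t\,p(a)\xi^T+t'p(a')\xi'^T\big)}{\det M}=\big(1+tK(a,a)\big)\big(1+t'K(a',a')\big)-tt'K(a,a')K(a',a).$$
If $\rho$ were constant, we would have $K(a,a)=0$ and $K(a,a')K(a',a)=0$ for all $a,a'$.

Let $O$ be the nonempty open set of wave parameters where $p\ne0$. For fixed $a'\in O$, the equation $K(a,a')=0$ confines $\xi$ to a hyperplane. Within $O$ we can perturb $\xi$ in any direction, adjusting $\eta$ to keep it orthogonal. Hence $K(a,a')\ne0$ on a dense open subset of $O\times O$. The same holds for $K(a',a)$, so the product is nonzero somewhere. This proves the claim.

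By Lemma 8(a), at some point of the fibre $\rho$ has a nonzero derivative in the direction of some wave $e=e_{k+1}(\xi,\eta)$. Along the line in this direction, $DX$ changes by multiples of a rank-one matrix, so $\rho$ is affine. The line therefore contains a jet $w_1$ with
$$\rho(w_1)=0,\qquad d\rho(w_1)[e]\ne0.\tag{7}$$

**Step 3: a field for which $\rho$ vanishes to infinite order.** Translate the base point of $w_1$ to $0$, and let $f_1$ be the polynomial field representing $w_1$. The matrix $\Lambda=(\eta\xi^T-\xi\eta^T)/|\xi|^2$ is antisymmetric and satisfies $\Lambda\xi=\eta$. Consider the divergence-free fields
$$f=f_1+\Lambda\nabla\psi,\qquad\psi=O(|z|^{k+3}).$$
Their $k$-jets lie in $U$ near $0$. For these fields, $\rho$ is a smooth function of $z$ and of the derivatives of $\psi$ up to order $k+2$, and it vanishes at $z=0$.

Let $q(\partial)$ be the part of order $k+2$ of its linearisation in $\psi$, with coefficients frozen at $z=0$, $\psi=0$. Since
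$$\Lambda\nabla\frac{(\xi\cdot z)^{k+2}}{(k+2)!}=e,$$
condition (7) gives $q(\xi)\ne0$.

Adding to $\psi$ a homogeneous polynomial $\psi_n$ of degree $n\ge k+3$ changes $\rho$ by
$$q(\partial)\psi_n+O(|z|^{n-k-1}).$$
The operator $q(\partial)$ maps homogeneous polynomials of degree $n$ onto those of degree $n-k-2$. Indeed, its transpose is multiplication by the nonzero polynomial $q$, which is injective. We can therefore choose $\psi_{k+3},\psi_{k+4},\dots$ successively to cancel every Taylor coefficient of $\rho$. Borel's theorem provides a smooth $\psi$ with this Taylor series.

**Step 4: conclusion.** For this $f$, Lemma 9 and Step 1 give an operator $T$ of order at most $k$ satisfying (5), with $T^*1=\lambda$. Replace all coefficients by their Taylor series at $0$.

Over $\mathbb F$, both $DX_f$ and $DY_f$ are singular, so their adjugates have rank at most one. By (6),
$$R_fg=\Big(\sum_j\alpha_jg^j\Big)W_1+\Big(\sum_j\beta_jg^j\Big)W_2$$
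for some $W_1,W_2\in\mathcal X$ and $\alpha_j,\beta_j\in\mathcal D_k$. Identity (5) becomes
$$\partial_j\circ T^*=\alpha_j^*\circ W_1+\beta_j^*\circ W_2.$$
Lemma 10 with $P=T^*$ gives $d\le N_k$. ∎

## 6. Separating the stages: proof of (a)⇒(c)

Let (1) preserve volume. We extract from it a pair $X,Y$ satisfying the hypotheses of Proposition 11.

**Step 1: a uniform neighbourhood.** Take $n$ from Lemma 8(b) for $s$ points and $(k+1)$-jets. The stages and $\Phi$ are smooth functions of $(h,x,f)$ near the origin of $\mathbb R\times\mathbb R^d\times E_n$. A small closed ball in $E_n$ is covered by the closed sets
$$\{f:\det D\Phi_h^f(x)=1\text{ whenever }|h|,|x|\le1/m\},$$
with $m$ ranging over large integers. By Baire's theorem, one of them has an interior point $f_*$. Thus $\det D\Phi=1$ on a product neighbourhood $\mathcal N$ of $(0,0,f_*)$.

**Step 2: varying the field at one stage.** Consider any partition of $\{1,\dots,s\}$ into $t$ blocks. Identify the stages within each block, and keep one stage equation per block. This gives a consistent *merged scheme* of the form (1), with stages $Z_1,\dots,Z_t$. We again call its maps $G_i$.

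Fix a block $a$ and a field $f\in E_n$ near $f_*$. In the merged scheme, replace the jet at stage $a$ by an independent variable $w\in J^k$ near $j^kf_*(0)$. The stage $Z_a$ is then the base point $z$ of $w$. At every other stage keep $j^kf(Z_c)$.

Solve the $t$ stage equations for $x$ and for the $Z_c$ with $c\ne a$. At $h=0$ they say that all these points equal $z$, so the implicit function theorem applies. The input and output of the scheme become smooth functions $X^a(h,f;w)$ and $Y^a(h,f;w)$. Both equal $z+O(h)$, and their difference is $hG_0$.

Let $R^a$ be the operator (6) for this pair, evaluated along $w=j^kf(z)$. Then
$$R^a=hL^a+O(h^2),$$
where the remainder is $h^2$ times an operator with smooth coefficients, and
$$(L^ag)(z)=\partial_{w_a}G_0\big(0,z,j^kf(z),\dots,j^kf(z)\big)[\pi g_z].$$
Differentiating the consistency condition gives $\sum_aL^a=\mathrm{id}$. Hence $\sum_a\iota(L^a)=1$.

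Choose a block $a$ with $\iota(L^a)\ne0$ at $f=f_*$, $z=0$. By continuity, for small $h\ne0$ and $(f,z)$ near $(f_*,0)$,
$$\iota(R^a)(z)\ne0\qquad\text{and}\qquad DX^a_f(z)\text{ is invertible}.\tag{8}$$
There are finitely many partitions. Shrink $\mathcal N$ so that, for each partition and its chosen block, (8) holds at all stage points arising from $\mathcal N$ with $h\ne0$. We also require these data to lie in the uniqueness neighbourhoods of the implicit function theorem, both for the merged schemes and for the systems just solved.

**Step 3: fixing the coincidences among stages.** Fix a small $h\ne0$. In the corresponding slice of $\mathcal N$, choose $(x_0,f_0)$ at which the number of distinct stage points is maximal. Distinct stages stay distinct nearby, and by maximality equal stages stay equal.

Near $(x_0,f_0)$ the method therefore coincides with one merged scheme, whose stages are pairwise distinct. Let $a$ be its chosen block, and let $z_0$ be the value of that stage at $(x_0,f_0)$. Put
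$$X=X^a(h,f_0;\cdot),\qquad Y=Y^a(h,f_0;\cdot).$$

**Step 4: the determinants agree.** Let $f$ be any local divergence-free field with $j^{k+1}f(z)$ close to $j^{k+1}f_0(z_0)$. Step 2 gives a point $x=X_f(z)$ and pairwise distinct stages $Z_c$, with $Z_a=z$. By Lemma 8(b), there is $\tilde f\in E_n$ close to $f_0$ such that
$$j^{k+1}\tilde f(z)=j^{k+1}f(z),\qquad j^{k+1}\tilde f(Z_c)=j^{k+1}f_0(Z_c)\quad(c\ne a).$$
The $Z_c$ solve the merged stage equations for $(x,\tilde f)$. By uniqueness and Step 3, they are the actual stages of the method.

Differentiate the merged stage equations and the output formula. The resulting linear system determines the variation of the output from that of the input. Its coefficients depend only on $x$ and on the $(k+1)$-jets used at the stages. The system is therefore the same for $\tilde f$ as for the mixed data, which use $f$ at stage $a$ and $f_0$ elsewhere. Consequently
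$$DY_f(z)=D\Phi_h^{\tilde f}(x)\,DX_f(z).$$
Since $(h,x,\tilde f)\in\mathcal N$, we obtain $\det DY_f(z)=\det DX_f(z)$.

This identity holds on a neighbourhood of $j^{k+1}f_0(z_0)$. Both sides are polynomial in the derivatives of order $k+1$. It therefore holds at all $(k+1)$-jets over a small convex neighbourhood $U$ of $j^kf_0(z_0)$. This is hypothesis (i) of Proposition 11. After shrinking $U$, hypotheses (ii) and (iii) follow from (8).

Hence $d\le N_k$, and Theorem 1 is proved. ∎

## References

- [BL] E. Bronasco, A. Laurent, *Hopf algebra structures for the backward error analysis of ergodic stochastic differential equations*, arXiv preprint, July 2024.
- [BMV] A. Busnot Laurent, H. Munthe-Kaas, Venkatesh G. S., *The free tracial post-Lie-Rinehart algebra of planar aromatic trees for the design of divergence-free Lie-group methods*, arXiv:2603.28437.
- [Bo] G. Bogfjellmo, *Algebraic structure of aromatic B-series*, arXiv:1505.01973.
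- [CM] P. Chartier, A. Murua, *Preserving first integrals and volume forms of additively split systems*, IMA J. Numer. Anal. 27 (2007), 381–405.
- [DL] V. Dotsenko, P. Laubie, *Volume preservation of Butcher series methods from the operad viewpoint*, arXiv:2411.14143.
- [FS] K. Feng, Z. Shang, *Volume-preserving algorithms for source-free dynamical systems*, Numer. Math. 71 (1995).
- [GG] M. Grayson, R. Grossman, *Models for free nilpotent Lie algebras*, J. Algebra 135 (1990).
- [HLW] E. Hairer, C. Lubich, G. Wanner, *Geometric Numerical Integration*, 2nd ed., Springer, 2006.
- [IQ] A. Iserles, G. R. W. Quispel, *Why geometric numerical integration?*, arXiv:1602.07755.
- [IQT] A. Iserles, G. R. W. Quispel, P. S. P. Tse, *B-series methods cannot be volume-preserving*, BIT 47 (2007), 351–378.
- [La] A. Laurent, *The Lie derivative and Noether's theorem on the aromatic bicomplex for the study of volume-preserving numerical integrators*, arXiv:2307.07984.
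- [LMMV] A. Laurent, R. I. McLachlan, H. Z. Munthe-Kaas, O. Verdier, *The aromatic bicomplex for the description of divergence-free aromatic forms and volume-preserving integrators*, arXiv:2301.10998.
- [MV] H. Munthe-Kaas, O. Verdier, *Aromatic Butcher series*, Found. Comput. Math. 16 (2016); arXiv:1308.5824.
- [Q] G. R. W. Quispel, *Volume-preserving integrators*, Phys. Lett. A 206 (1995).
- [Re] C. Reutenauer, *Free Lie Algebras*, Oxford University Press, 1993.
- [Ru] M. Rumin, *Formes différentielles sur les variétés de contact*, J. Differential Geom. 39 (1994).
- [Sh] Z. Shang, *Construction of volume-preserving difference schemes for source-free systems via generating functions*, J. Comput. Math. 12 (1994).
- [SH] J. J. Sylvester, J. Hammond, *On Hamilton's numbers*, Phil. Trans. R. Soc. Lond. A 178 (1887).
- [XZ] H. Xue, A. Zanna, *Explicit volume-preserving splitting methods for polynomial divergence-free vector fields*, BIT 53 (2013), 265–281.
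- [ZB] Z. Zhu, A. Busnot Laurent, *Aromatic and clumped multi-indices: algebraic structure and Hopf embeddings*, arXiv:2603.13105.
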